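\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\ka}{\kappa}

\title{Sharp $L^p$ weighted Fourier restriction estimates for all $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
For every $p\ge2$ we find the best exponent $\beta$ in $\|Ef\|_{L^p(B^{n+1}(0,R),Hdx)}\lessapprox R^\beta\|f\|_2$, where $E$ is the extension operator of the paraboloid and $H$ is $n$-dimensional up to scale $\sqrt R$. We prove a conjecture of Du, Li, Wang and Zhang, and obtain the sharp $L^2\to L^p$ bounds for the Schr\"odinger maximal function in all dimensions, up to $R^\varepsilon$.
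\end{abstract}
\maketitle

\section{Introduction}

Let $n\ge2$, and let
$$Ef(x)=\int_{B^n(0,1)}e^{i(x'\cdot\xi+t|\xi|^2)}f(\xi)\,d\xi,\qquad x=(x',t)\in\R^n\times\R.$$
As in \cite{DLWZ}, a weight $H:\R^{n+1}\to[0,1]$ is \emph{$n$-dimensional up to scale $\sqrt R$} if its integral over any ball of radius $r\in[1,\sqrt R]$ is at most $C_Hr^n$. For such weights we study the estimate
\begin{equation}\label{main}
\|Ef\|_{L^p(B^{n+1}(0,R),Hdx)}\lessapprox R^\beta\|f\|_2 .
\end{equation}
Throughout, we write
$$\sigma=\frac12-\frac1p,\qquad \beta_k(\sigma)=\frac{k}{2(k+1)}-\frac{n+k}2\,\sigma,\qquad \sigma_k=\frac1{k(k+1)}.$$
Since $\beta_k-\beta_{k-1}=(\sigma_k-\sigma)/2$, the largest of $\beta_1,\dots,\beta_{n+1}$ is $\beta_{n+1}$ for $\sigma\le\sigma_{n+1}$, and is $\beta_k$ for $\sigma_{k+1}\le\sigma\le\sigma_k$.

Building on \cite{DGLZ,DZ}, Du, Li, Wang and Zhang \cite{DLWZ} proved \eqref{main} with $\beta=\beta_m$ for $p\le2+\frac4{m^3-m-2}$, when the wave packets of $f$ are tangent to an $m$-dimensional variety. The case $m=n+1$ covers arbitrary $f$. They conjectured that the correct range is $p\le2+\frac4{(m-1)(m+2)}$. Since then, Kim \cite{Kim} has refined the $L^2$ estimates and X.~Wang \cite{XW} has studied the cone, but we know of no improvement of the range. Our main result gives the sharp exponent in the conjectured range and for every larger $p$.

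\begin{thm}\label{thm1}
For every $p\ge2$ and every $H$ which is $n$-dimensional up to scale $\sqrt R$, the estimate \eqref{main} holds with
$$\beta=\beta(\sigma):=\max\{0,\beta_1(\sigma),\dots,\beta_{n+1}(\sigma)\}.$$
\end{thm}

We also prove the conjecture in the intermediate dimensions. The terminology is recalled in Section \ref{sec-wp}.

\begin{thm}\label{thm2}
Let $2\le m\le n+1$ and $1\le p\le2+\frac4{(m-1)(m+2)}$. For any $\varepsilon,\delta>0$ there is $\delta_{\deg}>0$ with the following property. Let $Z$ be an $m$-dimensional transverse complete intersection defined by polynomials of degree at most $R^{\delta_{\deg}}$, let $N\ge R^\delta$, and let $f$ be concentrated in wave packets from $\T_Z(N)$. If $H$ is $n$-dimensional up to scale $\sqrt R$, then
$$\|Ef\|_{L^p(B^{n+1}(0,R),Hdx)}\lesssim_{\varepsilon,\delta}N^CR^{\beta_m(\sigma)+\varepsilon}\|f\|_2 .$$
\end{thm}

\begin{remark}
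The powers of $R$ in both theorems are sharp up to $R^\varepsilon$, and the range of $p$ in Theorem \ref{thm2} cannot be extended upwards. See Section \ref{sec-eg}.
\end{remark}

As an application, the lower bounds of Du, Kim, Wang and Zhang \cite{DKWZ} for the Schr\"odinger maximal function are optimal.

\begin{cor}\label{cor}
Let $p\ge2$ and $\gamma=\max\{0,\beta_1(\sigma),\dots,\beta_n(\sigma)\}$. If $\widehat f$ is supported in $B^n(0,1)$, then
$$\Big\|\sup_{0<t\le R}|e^{it\Delta}f|\Big\|_{L^p(B^n(0,R))}\lessapprox R^\gamma\|f\|_2 .$$
In particular, $\gamma=0$ for $p\ge\max_{1\le k\le n}\big(2+\frac4{n-1+k+n/k}\big)$.
\end{cor}

The case $n=2$ is due to Du, Guth and Li \cite{DGL}, and the case $p=2$ to Du and Zhang \cite{DZ}. For $n\ge3$, the best previous range with $\gamma=0$ that we know of is that of Du and Li \cite{DL}, which improved on \cite{Wu,CMW}. Their exponents for $n=3,4$ are $2+\frac{26}{35}$ and $2+\frac{146}{245}$. The sharp ones are $2+\frac8{11}$ and $2+\frac47$.

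Section \ref{sec-wp} sets up the wave packets, Section \ref{sec-eg} recalls the examples, and Section \ref{sec-main} proves a proposition which implies the three results. In the proof we follow a random point through wave packets of all scales, and record the dimension of the set of directions at each scale. In terms of these dimensions, refined decoupling \cite{GIOW,DORZ} bounds the constructive interference, and polynomial partitioning bounds the energy passing through the point. The two bounds give the sharp exponent at a scale below which a two-ends condition holds.

Several ideas are borrowed. The broad-narrow analysis with a hierarchy of scales is from Bourgain and Guth \cite{BG}. The cellular, transverse and tangent cases, and transverse equidistribution, are from Guth \cite{Gu18}. Lemma \ref{sweep} is a multiscale relative of the multilinear Kakeya inequality in \cite{Gu10}. The two-ends reduction goes back to Wolff \cite{Wo}, and was combined with refined decoupling by Wang and Wu \cite{WW}.

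\subsection*{Notations.}
We write $A\lessapprox B$ if $A\le C_\varepsilon R^\varepsilon B$ for all $\varepsilon>0$. Implicit constants may depend on $n$, $p$ and $C_H$. Exponents denoted by $C$, and the constants in $O(\cdot)$, depend only on $n$. A quantity is \emph{negligible} if it decays faster than every power of $R$. We put $\lg=\log_R$.

\section{Wave Packet Decomposition}\label{sec-wp}

By \cite[Section 3]{Gu18}, $f$ is an almost orthogonal sum of pieces $f_{\theta,\nu}$, up to a negligible error. Here $f_{\theta,\nu}$ is supported in a ball $\theta$ of radius $R^{-1/2}$ with center $\omega_\theta\in B^n(0,1)$, and $\nu\in R^{(1+\delta)/2}\Z^n$. For $|t|\le10R$, the pieces with $|x'+2t\omega_\theta-\nu|\ge\frac12R^{1/2+\delta}$ contribute negligibly to $Ef(x)$. Let
$$T_{\theta,\nu}=\{x\in B^{n+1}(0,R):|x'+2t\omega_\theta-\nu|\le R^{1/2+\delta}\}.$$

An $m$-dimensional \emph{transverse complete intersection} $Z$ is the common zero set of $n+1-m$ polynomials whose gradients are linearly independent on $Z$. The set $\T_Z(N)$ consists of the pairs $(\theta,\nu)$ with two properties: $T_{\theta,\nu}$ lies within $NR^{1/2}$ of $Z$, and $(-2\omega_\theta,1)$ makes an angle at most $NR^{-1/2}$ with $T_zZ$ whenever $z\in Z\cap B^{n+1}(0,2R)$ is within $2NR^{1/2}$ of $T_{\theta,\nu}$. We call $f$ \emph{concentrated in wave packets from $\T_Z(N)$} if the other pieces are negligible in total. In that case we discard them.

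We also need intermediate scales. Let $K_0$ be an integer such that $R^{1/2}$ is a large fixed power of $K_0$, and let $R^b\in[1,R^{1/2}]$ be a power of $K_0$. The \emph{caps} of level $b$ are the cubes $\tau$ of side $2R^{-b}$ which partition $[-1,1]^n$. Let $\xi_\tau$ be the center of $\tau$, and $f_\tau=\sum_{\omega_\theta\in\tau}\sum_\nu f_{\theta,\nu}$. A \emph{packet} of level $b$ is a pair $P=(\tau,T)$, where $T$ is a lattice unit cube in the \emph{rescaled coordinates}
$$\big(R^{-b}(x'+2t\xi_\tau),\,R^{-2b}t\big).$$
Its \emph{amplitude} is $a(P)=\sup_{K_0T}|Ef_\tau|$.

In these coordinates, and up to a modulation, $Ef_\tau$ becomes an extension $u$ with frequencies $R^b(\xi-\xi_\tau)$. For a subcap $\tau'$ of relative size $1/K$, let $u_{\tau'}$ be the corresponding part of $u$. The packets $P'=(\tau',T')$ are now $K\times\dots\times K\times K^2$ tubes. We put $u_{P'}=\psi_{T'}u_{\tau'}$, where $\{\psi_{T'}\}$ is a Schwartz partition of unity with Fourier support in the dual box. Then $|u_{P'}|\lesssim a(P')$ on $K_0T'$, and $u_{P'}$ is negligible elsewhere. For a set $\cS$ of such packets, let $u_\cS=\sum_{P'\in\cS}u_{P'}$.

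We use the following refined decoupling inequality \cite[Theorem 1.2(a)]{DORZ}. It also follows by applying \cite[Theorem 4.2]{GIOW} on parallel $\ell$-planes.

\begin{thm}\label{dec}
Let $2\le\ell\le n+1$ and $q=\frac{2(\ell+1)}{\ell-1}$. Suppose that the caps occurring in $\cS$ lie within $O(1/K)$ of an affine $(\ell-1)$-plane. Let $\Omega$ be a union of $K$-cubes in a ball of radius $O(K^2)$, each meeting at most $\mu$ of the tubes $K_0T'$ from $\cS$. Then
$$\int_\Omega|u_\cS|^q\lessapprox\mu^{q/2-1}\sum_{P'\in\cS}\|u_{P'}\|_q^q,$$
up to a negligible error.
\end{thm}

\section{Sharp Examples}\label{sec-eg}

The following examples are from \cite{DORZ,DLWZ}. Let $2\le k\le n+1$, let $S=R^{1/(2k+2)}$, and let $c$ be a small constant. Take $f$ and $H$ to be the indicator functions of
\begin{align*}
\Omega&=\big[B^{n+1-k}_{cR^{-1/2}}\times(S^{-1}\Z^{k-1}+B^{k-1}_{c/R})\big]\cap B^n(0,1),\\
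\Gamma&=\big[B^{n+1-k}_{cR^{1/2}}\times(2\pi S\Z^{k-1}+B^{k-1}_c)\times(2\pi S^2\Z+B^1_c)\big]\cap B^{n+1}(0,R).
\end{align*}
For $1\le r\le\sqrt R$, an $r$-ball meets $\Gamma$ in measure $\lesssim r^{n+1-k}(1+r/S)^{k-1}(1+r/S^2)\lesssim r^n$. The phase is close to $2\pi\Z$ on $\Gamma\times\Omega$, so $|Ef|\sim|\Omega|$ on $\Gamma$. Since $|\Gamma|\sim R^{(n+k)/2}$ and $|\Omega||\Gamma|\sim R^{k/(k+1)}$, we get
$$\|Ef\|_{L^p(Hdx)}\gtrsim R^{\beta_k(\sigma)}\|f\|_2 .$$
Clearly $\beta\ge0$ is necessary in \eqref{main}, and $\beta_1\le\max\{0,\beta_2\}$. Hence Theorem \ref{thm1} is sharp. The wave packets of the example are tangent to a $k$-plane, and the cases $k=m$ and $k=m-1$ give the claims about Theorem \ref{thm2}, as in \cite[Section 3]{DLWZ}. For $k=1$ one uses a single wave packet.

\section{Main Proposition}\label{sec-main}

\begin{prop}\label{prop}
Let $\|f\|_2=1$, and suppose that $|Ef|\ge A$ on a set $X\subset B^{n+1}(0,R)$. Assume that $X$ has at most one point in each lattice unit cube, and at most $C_1r^n\log R$ points in each ball of radius $r\in[1,\sqrt R]$.
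\begin{enumerate}
\item[(a)] If $\sigma_{n+1}\le\sigma\le1/6$, then $A(\#X)^{1/2-\sigma}\lessapprox R^{\beta(\sigma)}$.
\item[(b)] If $f$ is as in Theorem \ref{thm2}, then $A(\#X)^{1/2-\sigma_m}\lessapprox N^CR^{\beta_m(\sigma_m)}$.
\end{enumerate}
\end{prop}

\begin{proof}[Deduction of the main results]
In each lattice unit cube $Q$ meeting $B^{n+1}(0,R)$, choose a point of the ball where $|Ef|$ is nearly maximal. Keep these points independently, with probabilities $\int_QH$. By Chernoff's bound, the resulting set satisfies the ball condition except with probability $R^{-C}$, where $C$ is as large as we like if $C_1$ is large. Apply the proposition to the dyadic level sets of $|Ef|$ and take expectations. This gives Theorem \ref{thm1} for $\sigma_{n+1}\le\sigma\le1/6$, and Theorem \ref{thm2} for $\sigma=\sigma_m$.

For $\sigma>1/6$, use $\beta(1/6)=0$ and $\|Ef\|_\infty\lesssim\|f\|_2$. Smaller $p$ follow from H\"older's inequality. Indeed, $B^{n+1}(0,R)$ has $H$-measure $\lesssim R^{(2n+1)/2}$, and by Wongkew's theorem \cite{Won} its part within $NR^{1/2}$ of $Z$ has $H$-measure $\lesssim N^CR^{(n+m)/2+O(\delta_{\deg})}$.

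For Corollary \ref{cor}, let $X$ contain one nearly maximizing point above each unit cube of $B^n(0,R)$. Part (a), with $2R$ in place of $R$, gives the range $\sigma\ge\sigma_{n+1}$, where $\gamma=\beta$. H\"older's inequality on $B^n(0,R)$ gives the rest.
\end{proof}

We now prove the proposition. We may assume that $X\ne\emptyset$ and $A\ge R^{-10n}$. Fix a small $h$ with $1/(2h)\in\Z$. It suffices to prove the estimates with a loss $R^{O(h)}$, for $R$ large in terms of $h$, $C_1$ and $\delta$. Put
$$M=\lg\#X,\qquad \ka_j=h^{n+3-j},\qquad K_j=R^{\ka_j},\qquad L_j=K_0^{n+1-j}\qquad(0\le j\le n+1).$$
Enlarging $R$ by a bounded factor, which is harmless, we assume that $K_0$ is an integer.

\subsection{Two tools}

Our random variables live on one finite probability space. Let $I(Y|W)$ be the random variable $-\lg\Pr(Y=y\mid W=w)$, evaluated at the values $y,w$ which occur. It is nonnegative and satisfies the chain rule $I(Y,Y'|W)=I(Y|W)+I(Y'|Y,W)$. A statement holds \emph{typically} if it has probability $1-o(1)$ as $R\to\infty$. We use only $O_h(1)$ such statements, so some outcome satisfies all of them.

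\begin{lem}\label{markov}
Each of the following holds typically.
\begin{enumerate}
\item[(i)] For a given function $G\ge0$, we have $G(Y,W)\le K_0R^{-I(Y|W)}\sum_yG(y,W)$.
\item[(ii)] $I(Y|W,W')\le I(Y|W)+\ka_0$.
\item[(iii)] For given sets $S(w)$, if $Y\in S(W)$ then $I(Y|W)\le\lg\#S(W)+\ka_0$.
\end{enumerate}
\end{lem}

\begin{proof}
The expectation of $G(Y,W)R^{I(Y|W)}/\sum_yG(y,W)$ is at most $1$, so (i) is Markov's inequality. For (ii), condition on $(W,W')$ and take $G=\Pr(Y=y\mid W=w)$. For (iii), take an indicator function.
\end{proof}

We use (ii) and (iii) without comment. Part (a) of the next lemma is a form of Yomdin's bound for near-critical values.

\begin{lem}\label{semi}
Let $\phi(z,t)$ be a semialgebraic function of complexity $O_h(1)$. Consider only those points of the box $\{|z|\le w,\ |t|\le L\}$ near which $\phi$ is $C^1$.
\begin{enumerate}
\item[(a)] On the set where $|\nabla_z\phi|\le\alpha$ and $|\partial_t\phi|\le\vartheta$, the values of $\phi$ lie in $O_h(1)$ intervals of length $\alpha w+\vartheta L$.
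\item[(b)] On the set where $|\phi|\le w$, $|\nabla_z\phi|\le1$ and $|\partial_t\phi|\ge\vartheta$, the values of $t$ lie in $O_h(1)$ intervals of length $w/\vartheta$.
\end{enumerate}
\end{lem}

\begin{proof}
A semialgebraic subset of a unit cube of bounded complexity has boundedly many components, and any two points of a component are joined within it by a path of bounded length \cite[Chapter 4]{YC}. For (a), apply this in the variables $(z/w,t/L)$ and integrate $d\phi$. For (b), apply it to the graph of $\phi$ in the variables $(z/w,t/L,\phi/w)$, and integrate $\vartheta|dt|\le|d\phi|+|dz|$.
\end{proof}

\subsection{Broad-narrow analysis}

Choose $x=(x',t)\in X$ uniformly at random, and let $P_0$ be the packet of level $0$ containing $x$. We construct a Markov chain of packets with nested caps, ending at level $1/2$. It passes through every level $c\in h\Z\cap[0,1/2]$, where we denote the packet by $P_c$ and its cap by $\tau_c$. Between two such levels it makes $h/\ka_1+1$ steps, and a packet that arrives early stays put. The steps are constructed in order, so the law of $P$ is known when we define the step $P\to P'$.

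Work in the rescaled coordinates of $P=(\tau,T)$. If the distance $\ka$ to the level being approached is less than $\ka_{n+1}$, we make a \emph{short step}. Pick $y\in K_0T$ with $|u(y)|\sim a(P)$, a cap $\tau'$ of that level with $|u_{\tau'}(y)|\gtrsim R^{-n\ka}a(P)$, and the tube $T'\ni y$. Staying put counts as a short step with $\ka=0$. Otherwise we make a \emph{regular step}, in four stages.

\emph{The type.} Let $a$ be $a(P)$ rounded down to a power of $2$, and let $Q_j$ be the lattice $K_j^2$-cube containing $T$. A subcap $\tau'$ of relative size $1/K_j$ is \emph{$j$-significant} if $\sup_{2Q_j}|u_{\tau'}|\ge K_j^{-n-1}a$. A \emph{$j$-slab} is the $1/K_j$-neighborhood of an affine $(j-1)$-plane in $\R^n$. The \emph{type} of the step is the least $\ell\in[1,n+1]$ such that $L_\ell$ $\ell$-slabs cover the centers of the $\ell$-significant caps. Fix such a cover, depending only on $(\tau,Q_\ell,a)$, and assign each of these caps to one slab. The step will raise the level by $\ka=\ka_\ell$. Write $K=K_\ell$ and $K_-=K_{\ell-1}$.

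\emph{The broad part.} If $\ell=1$, let $\mathcal B$ consist of one $0$-significant cap. If $\ell\ge2$, start with the $(\ell-1)$-significant caps. As long as some $(\ell-1)$-slab contains a fraction at least $(\log R)^2/L_{\ell-1}$ of the remaining centers, delete those caps. After $L_{\ell-1}$ deletions nothing would be left, contrary to the minimality of $\ell$. So the process stops at a nonempty set $\mathcal B$. Choose $\tau''\in\mathcal B$ uniformly at random, and fix $y\in2Q_{\ell-1}$ with $|u_{\tau''}(y)|\gtrsim K_-^{-n-1}a$.

\emph{The narrow part.} The subcaps of $\tau''$ which are not $\ell$-significant contribute at most $a/K$ at $y$. By pigeonholing, there are a slab $V$ of the cover and a dyadic number $a'$ such that $|u_{\cS_0}(y)|\ge K_-^{-C}a$. Here $\cS_0$ is the set of packets $(\tau',T')$ of amplitude $\sim a'$ such that $\tau'\subset\tau''$ is assigned to $V$ and $2K_0T'$ meets $2Q_\ell$. The label $\Lambda=(\tau,\ell,Q_\ell,a,\tau'',V,a')$ determines $\cS_0$.

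\emph{Balancing.} Fix $\Lambda$, and let $\pi$ be the conditional law of $P$. Call $P$ and $P'=(\tau',T')$ \emph{incident} if $y=y(P)$ lies in $2K_0T'$. In round $i=0,1,\dots$ we have a family of packets $P$ and a set $\cS_i$, such that each member of $\cS_i$ is incident to $\pi$-mass at most $K_0^{-i}$ of the family. Round $0$ starts with all $P$.

Split the family according to the dyadic number $\mu$ such that $P$ is incident to between $\mu$ and $2\mu$ members of $\cS_i$. For each subfamily, let $\cS^\flat$ consist of the members of $\cS_i$ incident to mass more than $K_0^{-i-1}$ of that subfamily. Double counting gives $\#\cS^\flat\le2\mu K_0^{i+1}$. If $|u_{\cS^\flat}(y)|\ge\frac12|u_{\cS_i}(y)|$, then $P$ stops, and we choose $P'$ uniformly among the members of $\cS_i$ incident to $P$. The rest of the subfamily enters round $i+1$ with $\cS_{i+1}=\cS_i\setminus\cS^\flat$.

All amplitudes and nonzero probabilities in the chain are at least $R^{-C}$. A packet $P$ in round $i$ has $|u_{\cS_i}(y)|\ge2^{-i}K_-^{-C}a$, so it is incident to some member of $\cS_i$. Hence every $P$ stops within $O_h(1)$ rounds. This completes the construction. By induction, $x\in3K_0T$ for every packet $(\tau,T)$ of the chain.

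Let $\Lambda^*$ consist of $\Lambda$ and the successive values of $\mu$. It has at most $K_0^C$ values given $\Lambda$, and also given $P'$. Moreover $\Pr(P',\Lambda^*\mid\Lambda)\le K_0^{-i}/\mu\le2K_0/\#\cS^\flat$. So, typically,
\begin{equation}\label{step}
|u_{\cS^\flat}(y)|\ge K_-^{-C}a,\quad I(P'|P)=\lg\mu+O(\ka_{\ell-1}),\quad I(P'|\Lambda^*)\ge\lg\#\cS^\flat-O(\ka_0).
\end{equation}
We allow an error $O(\ka_{\ell-1})=O(h\ka)$ in a regular step, and an error $O(\ka+\ka_0)$ in a short step. Between consecutive multiples of $h$ these add up to $O(h^2)$. With this allowance, all the one-step estimates below are trivial for short steps.

For a packet $P$ of level $b$ in the chain and a random variable $\cC$, define
$$\cE(P|\cC)=2\lg a(P)+nb+I(P|\cC),\qquad \cE(P,\cC)=\cE(P|\cC)+I(\cC).$$
Roughly, $R^{\cE(P|\cC)}$ is the total energy of the packets which the chain uses once $\cC$ is known. If $\cC$ depends only on $x$ and the chain up to $P$, the Markov property gives
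\begin{equation}\label{id}
\cE(P|\cC)-\cE(P'|\cC)=e_*-n\ka+I(P|P',\cC),\qquad e_*:=2\lg\frac{a(P)}{a(P')}-I(P'|P).
\end{equation}

From now on the letters $b,c,s,\rho$ denote multiples of $h$. Put $D(c)=\cE(P_c)$ and $F(c)=\cE(P_c|x)$. Then
\begin{equation}\label{goal}
2\lg A+(1-2\sigma)M\le(1-2\sigma)D(0)+2\sigma F(0).
\end{equation}
Define functions $e,g,\Delta$, constant on each interval $(c-h,c]$, by
$$F(c)=F(0)+\int_0^c(n-e),\qquad D(c)=D(0)-2\int_0^c(1-g),\qquad\Delta=e+2g.$$
One may think of $e$ as the rate of constructive interference, and of $g$ as measuring how sparsely a packet is used along its length. Since $D(c)-F(c)=M-I(x|P_c)$,
\begin{equation}\label{Delta}
\int_0^c\Delta=(n+2)c-I(x|P_c).
\end{equation}
On $(c-h,c]$, let $\ell(\cdot)$ be the largest type of a regular step up to level $c$, and put $\ell(0)=1$. Let $s_i$ be the largest $c\le1/2$ with $\ell(c)\le i$.

\begin{lem}\label{basic}
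Typically, up to errors $O(h)$,
$$\Delta\ge0,\qquad e\le\frac{\ell-1}{\ell+1}\Delta,\qquad\int_0^c\Delta\ge c,\qquad D(1/2)\le0.$$
In particular $g\ge0$ and $e\le(\ell-1)g$, with the same errors. In case (b) of the proposition, $s_m\ge\frac12-\lg N-O(h)$.
\end{lem}

\begin{proof}
Consider a regular step of type $\ell\ge2$, and fix $\Lambda^*$. A unit ball contains at most $K_-^C$ of the points $y(P)$. A $K$-cube near one of these points meets at most $2\mu$ tubes $K_0T'$ from $\cS^\flat$. By local constancy and Theorem \ref{dec},
$$\sum_P|u_{\cS^\flat}(y(P))|^q\le K_-^C\mu^{q/2-1}\,\#\cS^\flat\,a'^qK^{n+2}.$$
Lemma \ref{markov}(i) and \eqref{step} now give, up to the allowed error,
\begin{align*}
\tfrac q2e_*&\le(n+2)\ka+\lg\#\cS^\flat-\lg\mu-I(P|\Lambda^*)\\
&\le(n+2)\ka+I(P'|\Lambda^*)-I(P,P'|\Lambda^*)\le(n+2)\ka-I(P|P')=:\Delta_* .
\end{align*}
Thus $e_*\le\frac{\ell-1}{\ell+1}\Delta_*$. This also holds for $\ell=1$, since then $\mu\le K_0^C$ and $a\le K_0^Ca'$. Given $P'$ and the type, there are at most $K_0^CK^{n+2}$ choices of $P$, so $\Delta_*\ge0$ up to the allowed error. By \eqref{id} and $I(P|P',x)=O(\ka_0)$, the sums of $e_*$ and $\Delta_*$ over the steps in $[c-h,c]$ are $he+O(h^2)$ and $h\Delta+O(h^2)$. This proves the first two claims.

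The ball condition gives $I(x|P_c)\le(n+1)c+O(h)$, and with \eqref{Delta} this is the third claim. By local constancy and Plancherel's theorem, $\sum a(P)^2R^{n/2}\le K_0^C$, where the sum runs over the possible values of $P_{1/2}$. Lemma \ref{markov}(i) gives the fourth.

For the last claim we may assume $m\le n$. Consider a regular step starting below level $\frac12-\lg N-h$. For $\omega_\theta\in\tau$, the function $x'+2t\omega_\theta$ varies by $O(R^{1/2})$ on the box corresponding to $2Q_m$, and this box contains $x$. So each $m$-significant cap contains some $\omega_\theta$ with $(\theta,\nu)\in\T_Z(N)$ and $x\in T_{\theta,\nu}$. Fix $z\in Z$ within $NR^{1/2}$ of $x$. By tangency at $z$, all these $\omega_\theta$ are within $O(NR^{-1/2})$ of one affine $(m-1)$-plane. After rescaling this distance is $O(R^{-h})$. Hence $O(1)$ $m$-slabs suffice, and the type is at most $m$.
\end{proof}

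\subsection{Polynomial partitioning}

A \emph{cell} of \emph{order} $J\in[1,n+1]$ and \emph{duration} $\rho$ is a random variable $\cC$ whose value determines an interval of length at most $2R^\rho$ containing $t$, and a list of $r=n+1-J$ pairs $(\phi_i,\eta_i)$ with the following properties.
\begin{itemize}
\item $\phi_i$ is a $1$-Lipschitz semialgebraic function on $\R^{n+1}$ of complexity $O_h(1)$. It is $C^1$ near $x$, and $\eta_i\in\R^n$ satisfies $|\nabla_{x'}\phi_i(x)-\eta_i|\le R^{-h}$.
\item Each $\eta_i$ has a \emph{pivot} coordinate of size $\gtrsim_n1$, in which all later $\eta_{i'}$ vanish. Hence $|\eta_1\wedge\dots\wedge\eta_r|\gtrsim1$.
\end{itemize}
The cell is \emph{based at $s$} if it is a function of $(x,\tau_s)$. Let $\xi$ be the center of $\tau_{1/2}$, and $v=(-2\xi,1)$. At a given outcome, $\phi_i$ is \emph{$b$-tangent} if $b\le0$ or $|\partial_v\phi_i(x)|\le R^{-b}$. The cell is $b$-tangent if all the $\phi_i$ are.

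The next lemma expresses orthogonality and transverse equidistribution.

\begin{lem}\label{equi}
Let $\cC$ be a cell of order $J=n+1-r$ based at $s$. Typically, if $\cC$ is $c$-tangent, the following hold.
\begin{enumerate}
\item[(a)] Every regular step between levels $s$ and $c$ has type at most $J$.
\item[(b)] Suppose that $c-h\ge s$ and that $\cC$ has duration $2(c-h)$. Let $\cC'$ consist of $\cC$ and the integers $\lfloor R^{h-c}\phi_i(x)\rfloor$. Then
$$\cE(P_{c-h}|\cC')\le\cE(P_c|\cC)-rh+O(h^2),\qquad\cE(P_{c-h},\cC')\le\cE(P_c,\cC)+O(h^2).$$
\end{enumerate}
\end{lem}

\begin{proof}
(a) Consider such a step, of type $\ell\ge2$, and let $w$ be the width of $T$ in the original coordinates. The rescaled frequency $\zeta=w(\xi-\xi_\tau)$ is within $O(1/K)$ of the plane of $V$. By tangency, $\zeta\cdot\nabla_{x'}\phi_i(x)$ is within $1/K$ of a number determined by $(x,\cC,P)$.

Suppose that the component of $\nabla_{x'}\phi_i(x)$ parallel to $V$ exceeds $K_-/K$. Then $\tau''$ lies within $O(1/K_-)$ of an $(\ell-2)$-plane determined by $(x,\cC,P,V)$. Given $(x,\cC,P)$, the cap $\tau''$ is uniform in $\mathcal B$, and there are at most $L_\ell$ candidates for $V$. So this event has probability $\lesssim L_\ell(\log R)^2/L_{\ell-1}=o(1)$.

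Typically, therefore, every unit vector in $\Pi=\operatorname{span}\{\eta_i\}$ has component $O(K_-/K)$ parallel to $V$. This is also true when $\ell=1$. It follows that $r+\ell-1\le n$.

(b) Consider a regular step in $[c-h,c]$. Let $B$ be the lattice $K$-cube containing $y$, and put $W=(\cC',\Lambda^*,B)$. The cell confines the rescaled time of $y$ to an interval of length $K_-^C$. Since $y\in2K_0T'$, we get $I(W|P',\cC')=O(\ka_0)$.

Let $u_B$ be the sum of the at most $2\mu$ terms of $u_{\cS^\flat}$ whose $K_0$-dilated tubes meet $B$. By orthogonality, its squared $L^2$ norm at any fixed time is at most $K_0^CK^n\mu a'^2$. By the proof of (a), $|u_B|$ is locally constant at scale $K/K_-$ along $\Pi$. It is locally constant at scale $1$ in all other directions. Divide the part of $B$ over the above time interval into columns $\Sigma$, one for each unit cube of $\Pi^\perp\subset\R^n$. Then
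$$\sum_\Sigma\sup_\Sigma|u_B|^2\le K_-^CK^{n-r}\mu a'^2 .$$
For the column $\Sigma$ containing $y$, Lemma \ref{markov}(i) and \eqref{step} give
$$I(\Sigma|W)\le(n-r)\ka-e_*+O(\ka_{\ell-1}).$$

Next use the coordinates $(z,t)$ with $z=x'+2t\xi_\tau$. Given $W$, the point $x$ lies in a box of width $O(Kw)$ and length $O(w^2)$. At $x$, the function $\phi_i-\eta_i\cdot z$ has $z$-gradient at most $1/K$ and $t$-derivative $O(1/w)$. By Lemma \ref{semi}(a), its value lies in one of $O_h(1)$ intervals of length $w$. Since $\cC'$ gives $\phi_i(x)$ up to $w$, the same is true of $\eta_i\cdot z$. The column $\Sigma$ supplies the remaining coordinates, so $I(P|\Sigma,W)=O(\ka_{\ell-1})$.

Altogether, $I(P|P',\cC')\le(n-r)\ka-e_*+O(\ka_{\ell-1})$. Summing \eqref{id} over the steps gives
$$\cE(P_{c-h}|\cC')\le\cE(P_c|\cC')-rh+O(h^2).$$
This implies the first inequality. Lemma \ref{semi}(a), applied on the dilated tube of $P_c$, confines each $\phi_i(x)$ to $O_h(1)$ intervals of length $K_0R^c$. Thus $I(\cC'|P_c,\cC)\le rh+O(\ka_0)$, which gives the second.
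\end{proof}

The case $r=0$ needs no tangency. With $\cC=x$ it gives $e\le n+O(h)$. For any $\cC$ of duration $2b$ based at $s\le b$, it gives
\begin{equation}\label{orth}
\cE(P_b,\cC)\le\cE(P_c,\cC)+O(h)\qquad(b\le c).
\end{equation}

\begin{lem}\label{cut}
Let $\cC$ be a cell of order $J$ and duration $\rho$. Let $Y$ be a random variable which determines a line passing within $R^{c+h/2}$ of $x$, with direction $v_Y=(-2\xi_Y,1)$ and $|\xi_Y-\xi|\lesssim R^{c-\rho}$. There is a cell $\cC'$ with the same list as $\cC$ and, if $J\ge2$, a cell $\cC''$ with one more pair. Both have duration $\rho-h$, are functions of $(\cC,x)$, and divide each value of $\cC$ into $R^{O(h)}$ values. If $\rho-c\ge3h$, then typically either
\begin{equation}\label{cellular}
I(\cC'|\cC)\ge J\,I(\cC'|Y,\cC)-O(h^2),
\end{equation}
or $J\ge2$ and the new function of $\cC''$ is $(\rho-c-2h)$-tangent.
\end{lem}

\begin{proof}
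If $J=1$, just subdivide the time interval. Otherwise fix the value of $\cC$, project to $\R^J$ by deleting the pivot coordinates, and let $\pi$ be the conditional law of the projection of $x$. Put $w=R^{c+h/2}$ and $\vartheta=wR^{h-\rho}$, and let $d=d(h)$ be large.

By polynomial partitioning \cite{GK}, there is a nonzero polynomial of degree at most $d$ whose zero set has $O(d^J)$ complementary components, each with a fraction $O(d^{-J})$ of the mass. Let $\phi$ be the distance to a small generic translate of the zero set. Near every point of the support of $\pi$, it is $C^1$ with unit gradient. Divide the points within $w$ of the zero set into \emph{wall pieces}, using $R^h$ equal time intervals, and attach $\phi$ to these pieces. Divide the other points according to their component and to $d$ equal time intervals. Repeat the construction in each of the latter pieces, for $\lceil h\log R/\log d\rceil$ generations. Let $\cC'$ consist of $\cC$ and the final piece $O$ containing the projection of $x$.

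Say that a line \emph{visits} a piece if it passes within $w$ of one of its points. For a wall piece we also require $|\partial_{v_Y}\phi|\ge\vartheta$ at that point. Within one parent piece, a line visits at most $2d+1$ non-wall pieces. By Lemma \ref{semi}(b), it visits $O_h(1)$ wall pieces, where in every generation the wall pieces are formed with the same $R^h$ time intervals. So the sum of $\pi(O)^{1/J}$ over the visited non-wall pieces grows by a factor $O(1)$ per generation. For large $d$ we get
$$\sum_{O\text{ final and visited}}\pi(O)^{1/J}\le R^{h^2}.$$
By Lemma \ref{markov}(i), \eqref{cellular} typically holds if the line of $Y$ visits $O$.

If it does not, then $O$ is a wall piece and $|\partial_v\phi(x)|\le R^{c-\rho+2h}$. This forces $|\nabla_{x'}\phi(x)|\gtrsim_n1$. Let $\cC''$ consist of $\cC'$ and a rounding $\eta$ of this gradient, with the new pair $(\phi,\eta)$. On outcomes where $O$ is not a wall piece or the gradient is too small, use a non-pivot coordinate function as $\phi$.
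\end{proof}

To \emph{cut} a cell means to pass to $\cC'$ if \eqref{cellular} holds or $\rho-c<3h$, and to $\cC''$ otherwise. This decision depends on the outcome, as do the levels chosen below. However, there are only $O_h(1)$ possible sequences of decisions, and each fixed sequence defines cells on the whole probability space. \emph{We fix an outcome which is typical for all of them, and evaluate everything at this outcome.}

For real $1\le\lambda\le n+1$, put
$$\psi_\lambda(Y;\cC)=I(Y|\cC)+(\lambda-1)I(Y,\cC),\qquad\Psi_\lambda(c;\cC)=\cE(P_c|\cC)+(\lambda-1)\cE(P_c,\cC).$$
Passing from $\cC$ to a refinement $\cC'$ changes $\psi_\lambda$ by $\lambda I(\cC'|Y,\cC)-I(\cC'|\cC)$. So a cut always increases $\psi_\lambda$ by at most $O(h)$. The increase is at most $O(h^2)$ if \eqref{cellular} holds and $\lambda\le J$. The same is true of $\Psi_\lambda$ when $Y=P_c$. We iterate cuts in two ways.

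\begin{lem}\label{run}
Let $\cC_{c_0}$ be a $(c_0-2h)$-tangent cell of duration $2c_0$ based at $s$. There are cells $\cC_c$ for $s\le c\le c_0$, each $(c-2h)$-tangent, of duration $2c$ and based at $s$, whose orders $J(c)$ are nondecreasing in $c$. For all but $O(1)$ levels $c$,
\begin{equation}\label{runeq}
\Psi_\lambda(c-h;\cC_{c-h})\le\Psi_\lambda(c;\cC_c)-(n+1-J(c))h+O(h^2),\qquad1\le\lambda\le J(c).
\end{equation}
With the error $O(h)$, this holds for every $c$ and every $\lambda\le n+1$.
\end{lem}

\begin{proof}
Cut $\cC_c$ twice, with $Y=P_c$. Any new function is $(c-3h)$-tangent. Then apply Lemma \ref{equi}(b) to the initial part of the list which is known to be $c$-tangent. This is the whole list, unless $c$ is within $3h$ of $c_0$ or of a level where the order drops. The order drops at most $n$ times.
\end{proof}

Write $t_\rho=\lfloor R^{-\rho}t\rfloor$.

\begin{lem}\label{sweep}
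Let $\cC$ and $Y$ be as in Lemma \ref{cut}, with $\rho\le2c$ and with $\cC$ based at $0$ and $(\rho-c-2h)$-tangent. Cut repeatedly until reaching a cell $\cC^*$ of duration $\rho_0\ge c$. For $i\ge1$, let $\rho_i$ be the duration of the first cell of order at most $i$, or $\rho_0$ if there is none. Then $\rho_i\le\max\{\rho_0,c+s_i+2h\}$. If $\lambda'\le\lambda$ are positive integers, and either $\lambda'=1$ or $c+s_{\lambda'-1}\le\rho_0$, then
$$\psi_\lambda(Y;\cC)\ge\psi_{\lambda'}(Y;\cC^*)+\sum_{\lambda'\le i<\lambda}I(Y,t_{\rho_i})-O(h).$$
\end{lem}

\begin{proof}
The cell of duration $\rho'$ is $(\rho'-c-2h)$-tangent, so Lemma \ref{equi}(a) gives the bound on $\rho_i$. In particular, the order is at least $\lambda'$ except during the last three cuts. Follow $\psi$ along the cuts, lowering its index from $i+1$ to $i$ at duration $\rho_i$. Each lowering splits off a term which is at least $I(Y,t_{\rho_i})-O(\ka_0)$. All but $O(1)$ of the cuts cost $O(h^2)$, and the others cost $O(h)$.
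\end{proof}

We have two lower bounds for the terms which are split off. Let $0\le b\le c$ and $\rho\le c+b+2h$. The ball condition gives $I(x|Y,t_\rho)\le nc+b+O(h)$, and hence
\begin{equation}\label{low1}
I(Y,t_\rho)\ge I(Y|x)+M-nc-b-O(h).
\end{equation}
Since $I(t_{2b}|t_\rho)\le c-b+O(h)$, applying \eqref{orth} to $\cC=t_{2b}$ gives
\begin{equation}\label{low2}
\cE(P_c,t_\rho)\ge D(b)-(c-b)-O(h).
\end{equation}

\subsection{The main inequality}

Until the end of the paper we omit errors $O(h)$.

\begin{lem}\label{key}
Let $2\le k\le n+1$. Let $\cC$ be a $(c-2h)$-tangent cell of order $J$ and duration $2c$ based at $0$, and put $\Theta=\Psi_J(c;\cC)-(J-1)D(c)$. Then
\begin{equation}\label{keyeq}
\Theta+nD(c)\ge kF(c)+\sum_{i=1}^{k-1}(M-nc-b_i)+\sum_{i=k}^n\big(D(b_i)-(c-b_i)\big)+\frac1k\int_{b_k}^{b_{k+1}}e
\end{equation}
for each of the following two choices, where $b_i=c$ for $i>n$:
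\begin{enumerate}
\item[(I)] $b_i=\min\{s_i,c\}$ for $i<k$, and $b_i=c$ for $i\ge k$;
\item[(II)] $b_i=\min\{s_i,c\}$ for $i\le n$, except that, if $k<n$, $b_{k+1}$ is a suitable level in $[b_k,\min\{s_{k+1},c\}]$.
\end{enumerate}
\end{lem}

\begin{proof}
(I) Apply Lemma \ref{sweep} with $Y=P_c$, $\rho_0=c$, $\lambda=J$ and $\lambda'=1$. For $i\ge J$ we have $\rho_i=2c$, and so $\cE(P_c,t_{\rho_i})=D(c)$. The last cell is a function of $x$. Therefore
$$\Theta+nD(c)\ge F(c)+\sum_{i=1}^n\cE(P_c,t_{\rho_i}).$$
Use \eqref{low1} for $i<k$, and $\cE(P_c,t_{\rho_i})\ge D(c)$ for $i\ge k$.

(II) Put $s=b_k$. If $s\ge c-2h$, the claim follows from (I), because $g\ge0$ and $e\le n$. So assume $s=s_k<c-2h$. Then $J\ge k+1$ by Lemma \ref{equi}(a).

\emph{Step 1: durations from $2c$ to $c+s$.} Apply Lemma \ref{sweep} with $Y=P_c$, $\rho_0=c+s$, $\lambda=J$ and $\lambda'=k+1$. Call the last cell $\cC^*$, and define
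$$b_{k+1}=c_1:=\min\{\rho_{k+1}-c,\ s_{k+1}\}.$$
This equals $c$ when $k=n$. For $i>k$ we have $\rho_i\le c+b_i+2h$, so \eqref{low2} gives
\begin{equation}\label{s1}
\Theta+nD(c)\ge\Psi_k(c;\cC^*)+\cE(P_c,\cC^*)+\sum_{i=k+1}^n\big(D(b_i)-(c-b_i)\big).
\end{equation}

\emph{Step 2: durations from $c+s$ to $c$.} For $s\le b\le c$, let
$$U_b=\big(\tau_s,\ \lfloor R^{-b}(x'+2t\xi_{\tau_s})\rfloor,\ t_{b+s}\big).$$
This records a box of width $R^b$ and length $R^{b+s}$ containing $x$. Up to $K_0^C$ choices, $(\tau_b,U_b)$ determines $P_b$, and $(P_b,t_{b+s})$ determines $U_b$. Put
$$\iota(b):=\cE(P_b|U_b,\cC^*)+I(\tau_s|x)-F(b)=I(\tau_b|U_b,\cC^*)-I(\tau_b|\tau_s,x).$$
Since $(\tau_s,x)$ determines $(U_b,\cC^*)$, we have $\iota\ge0$. We also have $\iota(c)\ge\iota(c_1)$. This follows from the chain rule, because
$$I(\tau_{c_1}|U_c,\cC^*)\ge I(\tau_{c_1}|U_{c_1},\cC^*),\qquad I(\tau_c|\tau_{c_1},U_c,\cC^*)\ge I(\tau_c|\tau_{c_1},x).$$
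Apply Lemma \ref{sweep} to $\cC^*$ with $Y=U_c$, $\rho_0=c$, $\lambda=k$ and $\lambda'=1$. By \eqref{low1} and $I(U_c|x)=I(\tau_s|x)$,
\begin{equation}\label{s2}
\Psi_k(c;\cC^*)=k\,\cE(P_c|U_c,\cC^*)+\psi_k(U_c;\cC^*)\ge kF(c)+k\iota(c)+\sum_{i=1}^{k-1}(M-nc-b_i).
\end{equation}

\emph{Step 3: a broad estimate inside the box $U_{c_1}$.} We claim that
\begin{equation}\label{s3}
\cE(P_c,\cC^*)+\frac{\iota(c_1)}k\ge D(s)-(c-s)+\frac1k\int_s^{c_1}e.
\end{equation}
If $c_1=s$, this follows from \eqref{low2}. Otherwise the order in Step 1 was at most $k+1$ at a duration at least $c+c_1$. So $\cC^0=(\cC^*,U_{c_1})$, with the first $n-k$ pairs of $\cC^*$, is a $(c_1-2h)$-tangent cell of order $k+1$ and duration $2c_1$ based at $s$.

Apply Lemma \ref{run} to $\cC^0$. There is a step of type greater than $k$ in $[s,s+h]$. By Lemma \ref{equi}(a), the order therefore remains $k+1$ down to level $s+3h$. The last cell is a function of $(x,\tau_s)$. Summing \eqref{runeq} with $\lambda=k+1$, we get
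$$F(s)-I(\tau_s|x)+kD(s)+(n-k)(c_1-s)\le\cE(P_{c_1}|\cC^0)+k\,\cE(P_{c_1},\cC^0).$$
The first term on the right is $F(c_1)+\iota(c_1)-I(\tau_s|x)$. For the second, \eqref{orth} gives
$$\cE(P_{c_1},\cC^0)=\cE(P_{c_1},\cC^*,t_{c_1+s})\le\cE(P_c,\cC^*,t_{c_1+s})\le\cE(P_c,\cC^*)+c-c_1 .$$
Since $F(c_1)-F(s)=\int_s^{c_1}(n-e)$, this proves \eqref{s3}.

Combining \eqref{s1}, \eqref{s2} and \eqref{s3} with $k\iota(c)\ge\iota(c_1)/k$ gives \eqref{keyeq}.
\end{proof}

We now rewrite \eqref{keyeq} as an integral. Let $j=1+\sum_{i=1}^n\mathbf 1_{(b_i,c]}$ on $(0,c]$. By the definitions and \eqref{Delta},
$$F(c)+M-nc-D(c)=\int_0^c(2-e-2g),\qquad D(b)-(c-b)-D(c)=\int_b^c(1-2g).$$
So \eqref{keyeq} says that
$$F(0)-\Theta\le\int_0^c\Big[ke-\frac ek\mathbf 1_{(b_k,b_{k+1}]}+2\big(k-1+(j-k)_+\big)g-(n+k+j-2)\Big].$$
Multiply by $2\sigma_k$, add $(1-2\sigma_k)(D(0)-D(c))$, and note that $4\beta_k(\sigma_k)=2\sigma_k(k^2-n-k)$. We obtain
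\begin{equation}\label{vertex}
(1-2\sigma_k)(D(0)-D(c))+2\sigma_k(F(0)-\Theta)\le4\beta_k(\sigma_k)\,c+2\sigma_k\int_0^c\chi,
\end{equation}
where
$$\chi=k-j+ke-\frac ek\mathbf 1_{(b_k,b_{k+1}]}+\big(2(j-k)_+-k(k-1)\big)g.$$

Below the level $\min\{s_k,c\}$ we have $j=\ell\le k$, for both choices (I) and (II). Substituting $2g=\Delta-e$ and using Lemma \ref{basic}, we find
$$\chi\le(k-\ell)\Big(1-\frac k{\ell+1}\Delta\Big)\le(k-\ell)(1-\Delta)$$
there. The weight $k-\ell$ is nonnegative and nonincreasing, and $\int_0^b(1-\Delta)\le0$ for all $b$. Summation by parts gives
\begin{equation}\label{narrow}
\int_0^{\min\{s_k,c\}}\chi\le0.
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop}(b)]
Take $k=m$, $c=1/2$, the constant cell, and choice (I). Then $\Theta=D(1/2)\le0$. Above $s_m$ we have $j=m$, so $\chi\le me\le mn$. By \eqref{narrow} and Lemma \ref{basic}, $\int_0^{1/2}\chi\le mn\lg N$. Now \eqref{goal} and \eqref{vertex} give the result.
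\end{proof}

\subsection{The two-ends scale}

\begin{proof}[Proof of Proposition \ref{prop}(a)]
Apply Lemma \ref{run} to the constant cell, with $c_0=1/2$ and $s=0$. Extend $J$ to be constant on each $(b-h,b]$. By Lemma \ref{equi}(a), $J(b)\ge\ell(b-2h)$ for $b\ge2h$. Let $\bar c$ be the largest level with $2\sigma J(\bar c)\le1$, or $0$ if there is none. Choose $c\in[0,\bar c]$ to minimize $\int_0^c(g-1/\ell)$. Then
\begin{equation}\label{ends}
\int_b^c\Big(g-\frac1\ell\Big)\le0\quad(b\le c),\qquad\int_c^b\Big(g-\frac1\ell\Big)\ge0\quad(c\le b\le\bar c).
\end{equation}

\emph{Levels above $c$.} Put $\lambda(b)=\min\{J(b),1/(2\sigma)\}$ and
$$\Phi(b)=2\sigma\Psi_{\lambda(b)}(b;\cC_b)+(1-2\sigma\lambda(b))D(b).$$
Then $\Phi(1/2)=D(1/2)\le0$. Since $\cE(P_b,\cC_b)\ge D(b)$, lowering $\lambda$ in this expression does not increase it. Summing \eqref{runeq}, we get
$$\Phi(c)\le\int_c^{1/2}\big[2(1-2\sigma\lambda)(1-g)-2\sigma(n+1-J)\big].$$
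Above $\bar c$ the integrand is at most $0$. Below $\bar c$ it equals
$$4\beta_{J-1}(\sigma)+2(1-2\sigma J)(1/J-g).$$
Here $\beta_{J-1}\le\beta$, including the case $\beta_0\le0$. Replacing $1/J$ by $1/\ell$ costs $O(h)$ in the integral. The weight $1-2\sigma J$ is nonnegative and nonincreasing on $(c,\bar c]$, so by \eqref{ends} the second term has integral at most $0$. Therefore
\begin{equation}\label{top}
\Phi(c)\le4\beta(\sigma)(1/2-c).
\end{equation}
If $c=0$ we are done, because $\Phi(0)$ is at least the right side of \eqref{goal}. Otherwise $\lambda(c)=J(c)$, and $\Phi(c)=2\sigma\Theta+(1-2\sigma)D(c)$, with $\Theta$ defined from $\cC_c$ as in Lemma \ref{key}.

\emph{Levels below $c$.} Let $2\le k\le n+1$, and use choice (II). Since $e\le(\ell-1)g$, on $(b_k,c]$ we have
$$\chi\le\begin{cases}(k+1)g-1&\text{where }j=\ell=k+1,\\ (k+4)g-2&\text{where }j=k+2,\ \ell=k+1,\\ (\ell-k)\big((k+2)g-1\big)&\text{where }j=\ell\ge k+2.\end{cases}$$
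The three cases occur in this order, so the coefficient of $g$ is nonnegative and nondecreasing. By \eqref{ends}, the integral does not decrease when $g$ is replaced by $1/\ell$. Each expression is then at most $0$, since $k\ge2$. Together with \eqref{narrow} this gives $\int_0^c\chi\le0$. By \eqref{vertex}, the inequality
\begin{equation}\label{bottom}
(1-2\sigma')(D(0)-D(c))+2\sigma'(F(0)-\Theta)\le4c\max_{1\le i\le n+1}\beta_i(\sigma')
\end{equation}
holds at $\sigma'=\sigma_2,\dots,\sigma_{n+1}$. Both sides are affine in $\sigma'$ between consecutive ones of these values, so \eqref{bottom} also holds at $\sigma'=\sigma$.

Adding \eqref{top} and \eqref{bottom}, and restoring the errors, we obtain
$$(1-2\sigma)D(0)+2\sigma F(0)\le2\beta(\sigma)+O(h).$$
By \eqref{goal}, this completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BG} J. Bourgain and L. Guth, \emph{Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. 21 (2011), 1239--1295.

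\bibitem{CMW} Z. Cao, C. Miao and M. Wang, \emph{$L^p$-estimate of Schr\"odinger maximal function in higher dimensions}, arXiv:2105.03378.

\bibitem{DGL} X. Du, L. Guth and X. Li, \emph{A sharp Schr\"odinger maximal estimate in $\R^2$}, Ann. of Math. 186 (2017), 607--640.

\bibitem{DGLZ} X. Du, L. Guth, X. Li and R. Zhang, \emph{Pointwise convergence of Schr\"odinger solutions and multilinear refined Strichartz estimates}, Forum Math. Sigma 6 (2018), e14.

\bibitem{DKWZ} X. Du, J. Kim, H. Wang and R. Zhang, \emph{Lower bounds for estimates of the Schr\"odinger maximal function}, Math. Res. Lett. 27 (2020), 687--692.

\bibitem{DL} X. Du and J. Li, \emph{$L^p$ estimates of the maximal Schr\"odinger operator in $\R^n$}, arXiv:2404.10958.

\bibitem{DLWZ} X. Du, J. Li, H. Wang and R. Zhang, \emph{$L^p$ weighted Fourier restriction estimates}, arXiv:2404.10951.

\bibitem{DORZ} X. Du, Y. Ou, K. Ren and R. Zhang, \emph{Weighted refined decoupling estimates and application to Falconer distance set problem}, arXiv:2309.04501.

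\bibitem{DZ} X. Du and R. Zhang, \emph{Sharp $L^2$ estimates of the Schr\"odinger maximal function in higher dimensions}, Ann. of Math. 189 (2019), 837--861.

\bibitem{Gu10} L. Guth, \emph{The endpoint case of the Bennett--Carbery--Tao multilinear Kakeya conjecture}, Acta Math. 205 (2010), 263--286.

\bibitem{Gu18} L. Guth, \emph{Restriction estimates using polynomial partitioning II}, Acta Math. 221 (2018), 81--142.

\bibitem{GIOW} L. Guth, A. Iosevich, Y. Ou and H. Wang, \emph{On Falconer's distance set problem in the plane}, Invent. Math. 219 (2020), 779--830.

\bibitem{GK} L. Guth and N. H. Katz, \emph{On the Erd\H{o}s distinct distances problem in the plane}, Ann. of Math. 181 (2015), 155--190.

\bibitem{Kim} J. Kim, \emph{Weighted decoupling with lower-dimensional frequency localization}, arXiv:2605.02246.

\bibitem{WW} H. Wang and S. Wu, \emph{Restriction estimates using decoupling theorems and two-ends Furstenberg inequalities}, arXiv:2411.08871.

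\bibitem{XW} X. Wang, \emph{Cone restriction estimates under half-scale dimensional conditions}, arXiv:2610.16294.

\bibitem{Wo} T. Wolff, \emph{An improved bound for Kakeya type maximal functions}, Rev. Mat. Iberoam. 11 (1995), 651--674.

\bibitem{Won} R. Wongkew, \emph{Volumes of tubular neighbourhoods of real algebraic varieties}, Pacific J. Math. 159 (1993), 177--184.

\bibitem{Wu} S. Wu, \emph{A note on the refined Strichartz estimates and maximal extension operator}, J. Fourier Anal. Appl. 27 (2021).

\bibitem{YC} Y. Yomdin and G. Comte, \emph{Tame geometry with application in smooth analysis}, Lecture Notes in Math. 1834, Springer, 2004.

\end{thebibliography}
\end{document}
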